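\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\genus}{genus}

\title[Nine minimal tori in bumpy three-spheres]{Existence of nine embedded minimal tori in three-spheres with a bumpy metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

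\begin{document}

\begin{abstract}
We prove that every bumpy metric on the three-sphere admits at least nine embedded minimal tori, with Morse indices $5,6,6,7,7,7,8,8,9$. No curvature assumption is made. This confirms White's conjecture for generic metrics. We also find five embedded minimal tori whenever each stable minimal sphere has a contracting neighborhood. Both counts were previously known for positive Ricci curvature. The proof combines the multiplicity one theorem of Wang and Zhou with a min-max theory relative to the tori that are trapped near stable spheres.
\end{abstract}

\maketitle

\section{Introduction}

Yau's 1982 list of problems \cite{Yau} asks for four embedded minimal spheres in every Riemannian three-sphere. Simon and Smith \cite{Smi} found one. Wang and Zhou found four when the metric is bumpy or has positive Ricci curvature \cite{WZ}, and recently two for every metric \cite{WZ2}. Here a metric is \emph{bumpy} if no closed embedded minimal surface has a nontrivial Jacobi field. Such metrics are generic \cite{W91}.

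The corresponding problem in genus one is due to White \cite{W89,W91}. The Clifford tori form a copy of $\RP^2\times\RP^2$. This led him to conjecture that every metric on $S^3$ has five embedded minimal tori, and that a generic metric has nine. He proved both statements near the round metric, and he found one torus when the Ricci curvature is positive. For positive Ricci curvature, X.~Li and Z.~Wang \cite{LW} obtained four tori, and nine if the metric is also bumpy. Independently, Chu and Y.~Li \cite{CL} obtained five under the same curvature assumption, and they listed the generic case as an open problem. The later work on prescribed genus \cite{Chu,CLW1,CLW2} also assumes positive Ricci curvature. To our knowledge, even one embedded minimal torus was not known to exist for a generic metric. We remove the curvature assumption.

\begin{theorem}\label{thm:bumpy}
Let $g$ be a bumpy metric on $S^3$. Then $(S^3,g)$ contains nine distinct embedded minimal tori whose Morse indices are $5,6,6,7,7,7,8,8,9$.
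\end{theorem}

Nondegenerate minimal surfaces persist under perturbation, so there are nine embedded minimal tori for an open and dense set of metrics.

Theorem \ref{thm:bumpy} is a case of a more general result. Following Song \cite{Song}, a \emph{contracting neighborhood} of a minimal sphere $S$ is a neighborhood foliated by spheres $S_t$, $|t|<1$, with $S_0=S$, whose mean curvature vectors for $t\neq0$ are nonzero and point towards $S$. Every strictly stable sphere has one. By the maximum principle it contains no other closed minimal surface.

\begin{theorem}\label{thm:main}
Let $g$ be a metric on $S^3$ in which every stable embedded minimal sphere has a contracting neighborhood. Then $(S^3,g)$ contains at least five embedded minimal tori. If in addition every embedded minimal torus is nondegenerate, then there are nine, of indices $5,6,6,7,7,7,8,8,9$.
\end{theorem}

Positive Ricci curvature rules out stable spheres, so Theorem \ref{thm:main} contains the existence theorems of \cite{LW} and \cite{CL}. It also shows that \emph{every} Riemannian three-sphere contains five embedded minimal tori or a degenerate stable minimal sphere. We do not settle White's conjecture when some degenerate stable sphere has no contracting neighborhood.

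\subsection{Sketch of the proof}
We lower the area of a $9$-parameter family of tori through one critical level after another. At a multiplicity one minimal sphere we pinch a short essential curve. This scheme is due to Chu and Li \cite{CL}. Without positive Ricci curvature there are two new kinds of limits. A limit can be a multiple of a stable sphere, with the handle formed by necks between the sheets. It can also be disconnected.

We do not try to exclude multiples of stable spheres. We call a torus \emph{trapped} if it lies in a thin mean convex neighborhood of a stable sphere, and we stop counting its area. Mean convexity allows us to keep trapped tori trapped during later deformations. The topology survives for the following reason. For a pinched torus, record which of its two meridians is pinched and, if both are, at which point of $S^3$. This gives a map to the suspension $S^4$, and hence a relative cohomology class $u$ of degree five. All trapped tori miss a fixed ball, so the map extends over them. Thus $u$ cannot be carried by pinched and trapped tori alone.

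Near a disconnected limit we cut the surface and discard the part that carries no homology. The resulting families are only upper semicontinuous, and we prove a deformation theorem for them. Finally, an explicit interpolation turns a family close to a minimal torus into that torus exactly. It follows that a nondegenerate torus accounts for at most one cohomology class, which gives the number nine. Neither the Smale conjecture nor the Lawson conjecture is used.

Several other ideas are borrowed. Working relative to lower genus appears in \cite{LW,CLW2}, and recording which loops are pinched appears in \cite{Chu}. The use of White's local min-max theorem follows Marques and Neves \cite{MN21}. Squeezing towards a stable surface and removing thin tubes are used in \cite{KLS,KL}. The selection of disjoint annuli is due to Pitts \cite{Pit}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} states the results we quote, defines our families, and proves the pinching, cutting and interpolation results. Section \ref{sec:minmax} develops the relative min-max theory. Section \ref{sec:morse} proves the Morse and Lusternik--Schnirelmann inequalities. Section \ref{sec:final} constructs the $9$-parameter family and proves Theorem \ref{thm:main}.

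\section{Preliminaries}\label{sec:prelim}

The balls $B(y,r)\subset S^3$ are taken in the round metric. Areas, volumes and annuli refer to the metric under consideration. Cohomology of parameter spaces is \v Cech cohomology with $\Z_2$ coefficients.

Parameter spaces are compact sets $X\subset\R^n$, and we put $\nu=3^n$. Let $Y\subset X$ be compact, with a neighborhood $O_y$ given for each $y\in Y$. Slightly enlarging the cubes of a fine grid gives finitely many open sets $O_i\subset O_{y_i}$ and continuous functions $\chi_i:X\to[0,1]$, compactly supported in $O_i$, with the following properties. The interiors of the sets $\{\chi_i=1\}$ cover $Y$. Each $O_i$ meets at most $\nu$ others. The $O_i$ are colored with $\nu$ colors, and sets of the same color are disjoint. We call this a \emph{standard cover} of $Y$.

\subsection{Notations in min-max theory}
In this paper a \emph{punctate surface} is a compact set $K\subset S^3$ which, away from finitely many singular points, is a smooth embedded surface of finite area homeomorphic to an open subset of a torus. The term comes from \cite{CL}. Such a $K$ defines a varifold $|K|$ and a mod $2$ cycle. The cycle bounds two complementary Caccioppoli sets, the \emph{sides} of $K$. Convergence and distance of surfaces refer to the pair (varifold, cycle), with the sum of the $\mathbf F$-metric and the flat metric.

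For $h\in C^\infty(S^3)$, a varifold $V$ and a Caccioppoli set $\Omega$, put
\[\A^h(V,\Omega)=\|V\|(S^3)-\int_\Omega h.\]
An \emph{$(\alpha,\delta)$-deformation} of $(K,\Omega)$ in an open set $U$ is an isotopy supported in $U$ that never raises $\A^h$ by more than $\delta$ and finally lowers it by at least $\alpha$. Concentric annuli with radii $s_i<r_i$ are \emph{admissible} if $2r_{i+1}<s_i$.

Fix integers $\cc$ and $J$. A pair $(V,\Omega)$ is \emph{$h$-critical} if it is $\A^h$-stationary and is a limit of pairs $(K_j,\Omega_j)$ as follows. Each $K_j$ is a punctate surface with at most $\cc$ singular points, and $\Omega_j$ is one of its sides. There are positive numbers $\alpha_j,\delta_j\to0$ such that, among any $J$ admissible annuli, there is one in which $(K_j,\Omega_j)$ has no $(\alpha_j,\delta_j)$-deformation.

We quote the Simon--Smith regularity theory in the following form.

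\begin{theorem}\label{thm:reg}\leavevmode
\begin{enumerate}
\item[(a)] Let $K$ be smooth in an open set $U$ and let $\delta>0$. Minimize the final area among isotopies supported in $U$ that never raise the area of $K$ by more than $\delta$. Every varifold limit of a minimizing sequence is stationary and integral in $U$.
\item[(b)] If $(V,\Omega)$ is $0$-critical, then $V=\sum m_i|\Sigma_i|$ for disjoint connected closed embedded minimal surfaces $\Sigma_i$. Moreover $\sum m_i\genus(\Sigma_i)\le1$ and $\partial\Omega=\sum m_i\Sigma_i$ mod $2$.
\item[(c)] Suppose that the metric is bumpy, and fix $\Lambda,\cc,J$. There is $h\in C^\infty(S^3)$ with the following property. If $\varepsilon_k\searrow0$ and $(V_k,\Omega_k)$ is $\varepsilon_kh$-critical with mass at most $\Lambda$, then a subsequence of $V_k$ converges to a varifold of the form in \textup{(b)}, with the same genus bound, in which every unstable component has multiplicity one.
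\end{enumerate}
\end{theorem}

Part (a) is the local statement proved in \cite[Lemma 7.4]{CD}. In (b), regularity is \cite[Theorem 7.1]{CD}, the genus bound is \cite{Ket}, and the description of $\partial\Omega$ is part of \cite[Section 4]{WZ}. Part (c) is the multiplicity one theorem of Wang and Zhou \cite[Sections 4--7]{WZ}, which builds on \cite{SS}. In these proofs the sweepouts serve only to produce a pair that is critical in the above sense. They are written for smooth surfaces, and are used for punctate surfaces in \cite{CL}. The singular points cause no change. Along a subsequence they converge to at most $\cc$ points, and after increasing $J$ by $\cc$ one works only in annuli whose closures miss these points.

The next theorem is standard; see \cite{CS,W87}, or \cite{Sha} with the index bound of \cite{EM}.

\begin{theorem}\label{thm:cpt}
Let $g_k\to g$ smoothly on $S^3$, and let $\Sigma_k$ be embedded $g_k$-minimal spheres or tori of bounded area. A subsequence converges, as varifolds and in Hausdorff distance, to an embedded minimal sphere or torus $\Sigma$ with multiplicity $m$. If $m=1$, the convergence is smooth. If $m\ge2$, then $\Sigma$ is a stable sphere.
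\end{theorem}

\begin{theorem}[{\cite{W94}, \cite[Theorem 6.1]{MN21}}]\label{thm:white}
Let $\Sigma$ be a nondegenerate closed embedded minimal surface of index $m$. There is a smooth family of diffeomorphisms $\Psi_v$, $v\in\overline B{}^m$, as $C^1$-close to $\Psi_0=\mathrm{id}$ as we wish, with the following properties. The function $v\mapsto\Area(\Psi_v\Sigma)$ has negative definite Hessian. Every mod $2$ cycle $K$ sufficiently close to $\Sigma$ in the flat metric satisfies $\max_v\Area(\Psi_vK)\ge\Area(\Sigma)$.
\end{theorem}

\subsection{Families of marked tori}
Let $L$ be a lattice with a quadratic form $Q$ isomorphic to the form $(m,n)\mapsto mn$ on $\Z^2$. Put $L_\R=L\otimes\R$ and $\T=L_\R/L$, so that $H_1(\T;\Z)=L$. The form $Q$ has two isotropic lines. The model is the first homology of a smooth torus in $S^3$ with its self-linking form. There, two disjoint cycles in the same class $c$ have linking number $Q(c)$.

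For an open set $G\subset\T$, let $\im G$ be the image of $H_1(G;\R)$ in $L_\R$. With $\perp$ referring to the intersection form, Poincar\'e duality gives
\begin{equation}\label{eq:dual}
G\cap G'=\emptyset\ \Rightarrow\ \im G'\subset(\im G)^\perp,\qquad
G\cup G'=\T\ \Rightarrow\ (\im G)^\perp\subset\im G'.
\end{equation}
For a continuous map $F:\T\to S^3$ and an open set $U\subset S^3$, put $H_F(U)=\im F^{-1}(U)$.

\begin{definition}
A \emph{marked torus} is a continuous map $F:\T\to S^3$, with image $K$, such that:
\begin{enumerate}
\item[(T1)] $K$ is a punctate surface, and $F$ is a homeomorphism over the complement in $K$ of a finite singular set.
\item[(T2)] Given finitely many open sets $U_k$ and classes $c_k\in H_F(U_k)$, there is a smooth embedding $F':\T\to S^3$ with self-linking form $Q$ such that $c_k\in H_{F'}(U_k)$ for all $k$.
\end{enumerate}
It is \emph{$r$-short} if $H_F(B(y,r))\ne0$ for some $y$. It is \emph{pinched} if this holds with one point $y$ for all $r>0$.
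\end{definition}

\begin{lemma}\label{lem:link}
Let $F$ be a marked torus.
\begin{enumerate}
\item If $r<1$ and $H_F(B(y,r))\neq0$, then $H_F(B(y,2r))$ contains an isotropic line.
\item If $F$ is a homeomorphism onto a smooth torus, then $Q$ is the self-linking form of that torus.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $H_F(B(y,2r))=H_F(B(y,r))$ is a line $\R c$. By \eqref{eq:dual}, $c\in H_F(S^3\setminus\overline B(y,3r/2))$. So (T2) gives two cycles in the class $c$ on an embedded torus that are separated by a sphere. Hence $Q(c)=0$.

(2) Let $Q'$ be the self-linking form. Take three parallel curves in a primitive class $c$ and apply (T2) to disjoint tubular neighborhoods of them. We get real numbers $n_1,n_2,n_3$ with $Q(c)=n_in_jQ'(c)$ for $i\neq j$. So the two forms have the same isotropic lines, and $Q=\pm Q'$. The identity $Q(c)^3=(n_1n_2n_3)^2Q'(c)^3$ fixes the sign.
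\end{proof}

\begin{definition}
Let $L$ be a local system of such lattices over $X$. A \emph{family} is a collection of marked tori $F_x$ with lattices $L_x$, images $K_x$, and $H_x=H_{F_x}$, which satisfies the following at every $x\in X$.
\begin{enumerate}
\item[(F1)] If $U\supset K_x$ is open, then for $x'$ near $x$ we have $K_{x'}\subset U$, and $F_{x'}$ and $F_x$ induce the same map $L\to H_1(U;\R)$.
\item[(F2)] If $c\in H_x(U)$, then $c\in H_{x'}(U)$ for $x'$ near $x$.
\item[(F3)] $F_x$ has at most $\cc$ singular points. There are at most $\cc$ mod $2$ cycles contained in $K_x$, called its \emph{limit parts}, such that for every sequence $x_k\to x$ a subsequence of $K_{x_k}$ converges to one of them.
\item[(F4)] Almost every point of $K_x$ has a neighborhood in which $K_x$ is a smooth disk and $K_{x'}$ is contained in a graph over this disk that tends to zero in $C^1$ as $x'\to x$.
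\end{enumerate}
The integer $\cc$ does not depend on $x$ and is called the \emph{complexity}.
\end{definition}

The maps $F_x$ need not depend continuously on $x$. By (F3), the integral against $|K_x|$ of a nonnegative continuous function is upper semicontinuous in $x$. So is the area of $K_x$ in a closed set.

Fix a smooth function $\beta$ with $\beta=0$ on $[0,1]$, $\beta'>0$ on $(1,\infty)$, and $\beta(t)=t$ for $t\ge2$. In polar coordinates on $\R^3$, the maps $t\mapsto(1-s)t+s\beta(t)$ are uniformly Lipschitz. They are diffeomorphisms for $s<1$. For $s=1$ the map sends the unit ball to its center and is a diffeomorphism outside that ball. After scaling, we call this the \emph{collapse} of a coordinate ball, run to time $s$.

\begin{lemma}\label{lem:ops}
The following operations take families to families and pinched tori to pinched tori.
\begin{enumerate}
\item Replace $F_x$ by $f_x\circ F_x$, where $f_x$ depends continuously on $x$ in $C^\infty$ and is a composition of orientation preserving diffeomorphisms and boundedly many collapses. If all $f_x$ are diffeomorphisms, the complexity is unchanged.
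\item \textup{(Discarding)} Let a closed surface $\Gamma$ divide $S^3$ into open sets $W_1,W_2$, and let $q\in\Gamma$. Let $O\subset X$ be open, and suppose that $K_x\cap\Gamma\subset\{q\}$ and $H_x(W_1)=L_\R$ for $x\in\overline O$. For $x\in O$, redefine $F_x$ to be $q$ on $F_x^{-1}(W_2)$. This replaces $K_x$ by $K_x\cap\overline W_1$ and does not change $H_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Properties (T1) and (F1) are clear. Cycles are compact, so each class in $H_x(U)$ lies in $H_x(U')$ for some $U'\Subset U$. This gives (F2). It also gives (T2), because $f_x$ is a uniform limit of orientation preserving diffeomorphisms. For the rest we use only that
\begin{equation}\label{eq:aeinj}
\text{almost every point of $f_x(K_x)$ has exactly one preimage in $K_x$.}
\end{equation}
By the area formula, push-forward by $f_x$ then agrees with taking the image, which gives (F3). For almost every image point, the preimage is a point where (F4) holds and $f_x|_{K_x}$ is an immersion. Together with (F1) this gives (F4).

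(2) By \eqref{eq:dual}, $H_x(W_2)=0$. So $H_x(U)$ is unchanged if $q\notin U$. If $q\in U$, we must show that a cycle $\gamma$ in $F_x^{-1}(U\cup W_2)$ has its class in $H_x(U)$. The complement of $F_x^{-1}(U)$ is a disjoint union of compact sets $C_1,C_2$ mapped into $W_1,W_2$. The cycle misses $C_1$, and $C_2$ has a neighborhood with trivial image in $L_\R$. So $[\gamma]$ is orthogonal to the image of a neighborhood of $C_1\cup C_2$, and \eqref{eq:dual} applies.

Thus (T2) and (F2) hold. Properties (T1), (F4) and the first half of (F1) are clear. Since $K_x$ has no area on $\Gamma$ for $x\in\overline O$, each new limit part is an old one or its intersection with $\overline W_1$. This gives (F3).

For the second half of (F1), represent classes by cycles in $F_{x'}^{-1}(W_1)$, where the map is unchanged. Only the case $x\in O$, $q\in K_x$ needs comment. Given an open set $U\supset K_x\cap\overline W_1$, take a ball $B\subset U$ about $q$ and put $U_1=(U\cap W_1)\cup B$. By Mayer--Vietoris, $H_1(U_1;\R)$ injects into $H_1(U_1\cup W_2;\R)$. Now apply the old (F1) to $U_1\cup W_2$.
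\end{proof}

\subsection{Pinching and cutting}
Let $\Sigma$ be a smooth embedded sphere or torus. Let $U_w=\Sigma\times(-w,w)$ be its tubular neighborhood, with projection $\pi$. We call $K$ \emph{$w$-close} to $\Sigma$ if $K\subset U_w$, $K$ is homologous mod $2$ to $\Sigma$ in $U_w$, and $\Area(K)<\Area(\Sigma)+w$. Then $N(y)=\#(K\cap\pi^{-1}(y))$ is odd almost everywhere, and
\begin{equation}\label{eq:excess}
\int_\Sigma(N-1)\le Cw .
\end{equation}
As $w\to0$, such surfaces converge to $\Sigma$ in the flat metric and in area, and hence also as varifolds. Call $y\in\Sigma$ \emph{good} if $\pi\circ F$ is a homeomorphism over a neighborhood of $y$. By Sard's theorem almost every $y$ with $N(y)=1$ is good. In particular $\pi\circ F$ has degree $\pm1$ when $w$ is small.

\begin{lemma}\label{lem:short}
Let $r>0$. A marked torus is $r$-short if its area is small enough. It is also $r$-short if it is $w$-close to a given sphere $\Sigma$ and $w$ is small enough.
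\end{lemma}

\begin{proof}
Suppose that $F$ is not $r$-short. Cover $K$ by open sets that lie in balls of radius $r$, and let $G_i$ be their preimages. Every $\xi\in H^1(\T;\R)$ vanishes on each $G_i$. So it is represented by a \v Cech cocycle of locally constant functions $\xi_{ij}$ on $G_i\cap G_j$. We will arrange that $\xi_{ij}=0$ on all triple intersections. Then all cup products on $H^1(\T;\R)$ vanish, which is false.

If the area is small, some translate of a fixed fine cubical grid in $\R^4$ has its codimension two skeleton disjoint from $K$. Slightly enlarged cubes then have no triple intersections on $K$.

In the second case, identify $\Sigma$ with a round sphere and take the dual cells of a fixed fine triangulation. By \eqref{eq:excess}, some rotation makes all triple points good. Enlarge the cells to open sets $D_i$ with the same nerve and connected intersections, so that triple intersections consist of good points. Put $G_i=(\pi F)^{-1}(D_i)$. Exactly one component of $G_i\cap G_j$ has odd degree over $D_i\cap D_j$, and it contains the preimage of every good point there. The values of $\xi_{ij}$ on these components form a cocycle on the nerve. The nerve is a sphere, so this cocycle is a coboundary, and we subtract it.
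\end{proof}

\begin{lemma}[Pinching]\label{lem:pinch}
There is $C=C(n)$ with the following property. Let $Y\subset O\subset X$, with $Y$ compact and $O$ open. Suppose that $F_x$ is $r$-short for $x\in Y$, where $Cr<1$. Then there are maps $f_x$ as in Lemma \ref{lem:ops}(1), equal to the identity for $x\notin O$, such that $f_x\circ F_x$ is pinched for all $x$ near $Y$. In the round metric each $f_x$ is $C$-Lipschitz, moves points by at most $Cr$, and is supported in $\nu$ balls of radius $Cr$.
\end{lemma}

\begin{proof}
By (F2) there is a standard cover of $Y$ inside $O$, with points $p_i$ such that $H_x(B(p_i,r))\ne0$ on $O_i$. Go through the colors $k=1,\dots,\nu$ in order. For $O_i$ of color $k$, run the collapse of $B(p_i,10^kr)$ to time $\chi_i(x)$. The earlier collapses move points by less than $(10^k-1)r$ in total. So $B(p_i,r)$ is sent to a point when $\chi_i(x)=1$.
\end{proof}

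The next result separates a family across a region where it has little area. The cost in area is arbitrarily small.

\begin{proposition}[Cutting]\label{prop:cut}
Let $\Gamma\times[0,1]$ be embedded in $S^3$, where $\Gamma$ is a sphere or torus, and let $R$ be its interior. There is $\mu_0=\mu_0(R,g,n,\cc)>0$ with the following property. Let $\mu\le\mu_0$ and suppose that $\Area(K_x\cap R)<\mu$ on an open set $O$. Let $Y\subset O$ be compact. Let $a:X\to\R$ be continuous with $\Area(K_x)<a(x)$. Then there is a family $K'_x$, unchanged outside $O$ and of complexity bounded in terms of $n$ and $\cc$, such that:
\begin{enumerate}
\item $K'_x\subset K_x\cup R$, and pinched tori remain pinched;
\item $\Area(K'_x)<a(x)$ on $X$, and $\Area(K'_x\cap R)<(\nu+1)\mu$ on $O$;
\item each point of $Y$ has a neighborhood on which all the new tori are pinched, or all miss one of the two components of $S^3\setminus R$.
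\end{enumerate}
\end{proposition}

\begin{proof}
Fix disjoint closed product slabs $R_1,\dots,R_\nu\subset R$.

\emph{Step 1: one surface.} Fix $y\in Y$, a slab $R_k$ and $\delta>0$. Some subslab, of width bounded below in terms of $n$ and $\cc$, contains no singular point of $K_y$. Apply Theorem \ref{thm:reg}(a) there. If $\mu_0$ is small, the monotonicity formula shows that the limit has no mass in the middle third. We now use the coarea formula and Sard's theorem. After an isotopy that raises area by at most $\delta$, the surface meets a slice $\Gamma\times\{t_0\}$ transversally in a union of circles $\gamma$, whose length $\lambda$ is as small as we wish.

There is a $C$-Lipschitz parametrization of an open subset of $\Gamma$ containing $\gamma$ by a bounded convex domain $0\in D\subset\R^2$, in which $\gamma$ has length at most $C\lambda$. For a torus, remove a horizontal and a vertical circle that miss $\gamma$. For a sphere, averaging gives a point $p\notin\gamma$ with $\int_\gamma\dist(\cdot,p)^{-1}\le C\lambda$, and we use the round exponential map at the antipode of $p$.

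Take a thin slab $|t-t_0|<b$. Let $\zeta(t)$ be a cutoff supported in it which rises to $1$, equals $1$ near $t_0$, and then falls. For $0\le s<1$ there are diffeomorphisms, supported in this slab, that act on the surface by $(z,t)\mapsto((1-s\zeta(t))z,t)$. The area of the image in the slab is at most $C\lambda\int|\zeta'|+O(b)$, uniformly in $s$. Take $b$ so small that this is at most $C\lambda$. Stop when $\gamma$ lies in the open coordinate ball of radius $b/3$ about $q=(0,t_0)$, and then collapse that ball. The area in the slab stays below $C\lambda$, which we may take less than $\delta$.

We have obtained a path of maps $f_s$, $0\le s\le1$, supported in $R_k$, that raises $\Area(K_y)$ by at most $2\delta$. By (F1), $f_1(K_x)$ meets the slice at most in $q$ for $x$ near $y$. If a circle of $\gamma$ is nonzero in $L$, then $f_1F_x$ is pinched for $x$ near $y$, by (F2). Otherwise all these circles bound disks in $\T$. Then one component of the complement of the closed thin slab carries all of $L_\R$. By (F2), the corresponding side $W_1$ of the slice satisfies $H_{f_1F_x}(W_1)=L_\R$ for $x$ near $y$.

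\emph{Step 2: the family.} Take a partition of unity $\zeta_0,\dots,\zeta_\nu$ on $S^3$ with $\zeta_k=1$ on $R_k$ for $k\ge1$. By upper semicontinuity there are continuous functions $a_k(x)>\int_{K_x}\zeta_k$ with $\sum a_k<a$. For each $y$ and $k\geq1$, choose $\delta$ and a neighborhood of $y$ so small that on this neighborhood, for all $s$,
\[\int_{f_s(K_x)}\zeta_k<a_k(x),\qquad \Area(f_s(K_x)\cap R_k)<\mu .\]
Take a standard cover of $Y$ inside $O$, fine enough for these inequalities and the conclusions of Step 1. If $O_i$ has color $k$, run the path for $(y_i,R_k)$ to time $\chi_i(x)$. The maps used at one parameter have disjoint supports. Finally, for each $i$ in the second case of Step 1, discard the other side of the slice on the interior of $\{\chi_i=1\}$. All assertions follow from Lemma \ref{lem:ops}.
\end{proof}

\subsection{Interpolation theorem}

\begin{theorem}\label{thm:interp}
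Let $T$ be a smooth embedded torus. There is $C=C(T,g,n)$ such that the following holds for small $w$. Suppose that $K_x$ is $w$-close to $T$ for $x$ in an open set $O$. Let $\tau:X\to[0,1]$ be continuous with compact support in $O$. Then there is a family $F'_x$, unchanged where $\tau=0$, which is $Cw$-close to $T$ on $O$, and such that $F'_x$ is a homeomorphism onto $T$ where $\tau=1$.
\end{theorem}

\begin{proof}
We spread the part of $K_x$ that is a single graph over all of $T$, using a triangular map of Knothe type. By Moser's theorem we may identify $T$ with $\R^2/\Z^2$ so that its area form is a constant multiple of $dy_1dy_2$. Divide $T$ into $\nu$ horizontal strips of equal width. Write $N_x$ for the sheet number of $K_x$.

Fix $x'\in\spt\tau$ and a strip. By (F1) and (F4), almost every $y$ with $N_{x'}(y)=1$ is the center of a rectangle on which $N_x\le1$ for all $x$ near $x'$. Apply \eqref{eq:excess}, Fubini's theorem and Lebesgue differentiation. We find such a rectangle $I\times I'$ in the strip, and a smooth probability density $b$ compactly supported in $I'$, for which
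\begin{equation}\label{eq:strip}
\int(N_x-1)\,b(y_2)\,dy<Cw
\end{equation}
at $x=x'$. By upper semicontinuity this also holds for $x$ near $x'$.

Take a standard cover of $\spt\tau$, using the $k$-th strip for color $k$. This gives $I_i,I'_i,b_i$. Let $\varphi_i$ be a partition of unity on $\spt\tau$ subordinate to the interiors of $\{\chi_i=1\}$. Let $a_i$ be a smooth probability density supported in $I_i$. Let $\zeta_i$ be a cutoff supported in $I'_i$ and equal to $1$ on $\spt b_i$. Put
\begin{gather*}
a_x(y)=1+\sum\chi_i(x)\zeta_i(y_2)\big(a_i(y_1)-1\big),\qquad b_x(y_2)=\sum\varphi_i(x)b_i(y_2),\\
k_{x,s}(y)=(1-s)y+s\Big(\int_0^{y_1}a_x(t,y_2)\,dt,\ \int_0^{y_2}b_x(t)\,dt\Big).
\end{gather*}
Here $a_x\ge0$, because different colors use different strips. The map $k_{x,s}:T\to T$ is smooth, has degree one, and is a diffeomorphism for $s<1$. Its Jacobian is
\[j_{x,s}=(1-s+sa_x)(1-s+sb_x).\]
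Wherever $N_x>1$ we have $a_x\le1$ and $a_xb_x=0$. So \eqref{eq:excess} and \eqref{eq:strip} give
\begin{equation}\label{eq:jac}
\int N_x\,j_{x,s}\,dy\le1+Cw,\qquad \int N_x\,j_{x,1}\,dy=1.
\end{equation}

Apply the maps $f_x(y,t)=(k_{x,s}(y),\lambda t)$ on $U_w$. As $\tau$ goes from $0$ to $1/2$, keep $s=0$ and decrease $\lambda$ from $1$ to a constant $\lambda_0>0$. This multiplies area by at most $1+Cw$. As $\tau$ goes from $1/2$ to $1$, increase $s$ to $1$ and put $\lambda=\lambda_0(1-s)$. The maps $k_{x,s}$ have bounded derivatives. So if $\lambda_0$ is small, \eqref{eq:jac} shows that all images are $Cw$-close to $T$.

Where $\tau<1$, the map $f_x$ agrees near $K_x$ with an orientation preserving diffeomorphism of $S^3$. Where $\tau=1$, it maps $K_x$ onto $T$, and \eqref{eq:aeinj} holds by the equality in \eqref{eq:jac}. Hence the proof of Lemma \ref{lem:ops}(1) gives all the axioms for $f_xF_x$, except (T1) where $\tau=1$. There $f_xF_x:\T\to T$ has degree $\pm1$, and we replace it by a homotopic homeomorphism. This does not change $H_x$. Indeed, over any open subset of $T$, a proper map of degree $\pm1$ is surjective on $H_1$.
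\end{proof}

\section{Relative min-max theory}\label{sec:minmax}

In Sections \ref{sec:minmax} and \ref{sec:morse} we fix $\Lambda>1$ and a metric $g$ with the following properties.
\begin{enumerate}
\item[(G1)] The set $\M$ of embedded minimal spheres and tori of area at most $\Lambda$ is finite.
\item[(G2)] The stable spheres $S_j\in\M$ have contracting neighborhoods. The unstable spheres in $\M$ are nondegenerate.
\item[(G3)] The areas of the unstable spheres in $\M$ are linearly independent over $\mathbb Q$, modulo the rational span of the areas of the other members.
\end{enumerate}
A \emph{level} is a number in $(0,\Lambda]$ that is a sum of areas of members of $\M$, with repetitions allowed. There are finitely many levels. Let $N_j\supset S_j$ be the open region between two leaves of a contracting neighborhood. We take the $N_j$ so thin that their closures do not cover $S^3$. They may intersect each other.

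\subsection{Admissible families and a relative cohomology class}

\begin{definition}
Let $X_0\subset X$ be closed. An \emph{admissible family} $\Phi$ over $(X,X_0,L)$ is a family together with
\begin{itemize}
\item an open set $P\supset X_0$ on which $F_x$ is pinched;
\item pairwise disjoint open sets $Z_j\subset X$ with $K_x\subset N_j$ for $x\in Z_j$.
\end{itemize}
The points of the compact set $Y=X\setminus(P\cup\bigcup Z_j)$ are \emph{active}. The \emph{height} of $\Phi$ is $\max_Y\Area(K_x)$, or $0$ if $Y$ is empty.
\end{definition}

Given $\Phi$ of complexity $\cc$, let $\Pi$ be the set of all admissible families over $(X,X_0,L)$ of complexity at most $\cc$ that agree with $\Phi$ on $X_0$. Let $\mathbf L(\Pi)$ be the infimum of their heights.

Let $E$ be the real line bundle over $X$ whose two unit vectors at $x$ are the two isotropic lines of $L_x$. We construct a nowhere zero section of $E\oplus\R^4$ over $X_0$. Choose $\psi:S^3\to S^3\subset\R^4$ homotopic to the identity. Choose $r>0$ so that $|\psi(p)-\psi(p')|<1$ whenever $p,p'$ are within round distance $4r$. By Lemma \ref{lem:link}(1) and (F2), there is a finite open cover $O_i$ of $X_0$, with points $p_i$ and locally constant isotropic lines $e_i\subset H_x(B(p_i,r))$ for $x\in O_i$. Let $\varphi_i$ be a subordinate partition of unity. At $x$, call the isotropic lines $e^+,e^-$, and let $s^\pm$ be the sum of the $\varphi_i(x)$ with $e_i=e^\pm$. Put
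\begin{equation}\label{eq:section}
\sigma(x)=\Big((s^+-s^-)e^+,\ s^+s^-\sum\varphi_i(x)\psi(p_i)\Big).
\end{equation}
If the first component vanishes, both lines occur. Balls that carry different lines intersect, by \eqref{eq:dual}. So all the relevant $p_i$ are within $4r$ of each other, and the second component is nonzero.

The homotopy class of $\sigma$ among nowhere zero sections does not depend on the choices. Indeed, partitions of unity can be interpolated, data for a smaller $r$ are also data for a larger $r$, and one small $r$ serves for a whole homotopy of $\psi$. Let
\[u\in H^5(X,X_0)\]
be the relative mod $2$ Euler class of $(E\oplus\R^4,\sigma)$. It depends only on $L$ and the tori over $X_0$, and it is natural under pullback.

\begin{proposition}\label{prop:positive}
If $u\neq0$, then $\mathbf L(\Pi)>0$.
\end{proposition}

\begin{proof}
The sets $\overline N_j$ all miss some ball. So we can choose $\psi$ and $r$ such that $\psi$ equals a constant $p_*$ on the $r$-neighborhood of $\bigcup N_j$. Suppose that $\mathbf L(\Pi)=0$. By Lemma \ref{lem:short}, some family in $\Pi$ is $r/2$-short at all active points. Then $X$ is covered by $\bigcup Z_j$ and finitely many sets $O_i$ as above. Take a partition of unity in which the function $\varphi_0$ belonging to $\bigcup Z_j$ vanishes on $X_0$. Add $\varphi_0p_*$ to the second component of \eqref{eq:section}.

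Where $\varphi_0=0$, the section is nonzero as before. Where $\varphi_0>0$, every relevant ball meets $K_x\subset\bigcup N_j$, so the second component is a positive multiple of $p_*$. Thus $\sigma$ extends to $X$ without zeros, and $u=0$.
\end{proof}

\subsection{Deformation theorem}
Assume that $0<\ell:=\mathbf L(\Pi)<\Lambda-1$. Let $\C$ be the finite set of pairs $(\sum m_i|\Sigma_i|,\sum m_i\Sigma_i)$ of mass $\ell$, where the $\Sigma_i\in\M$ are disjoint and $\sum m_i\genus(\Sigma_i)\le1$.

We first construct flows that push surfaces back into $N_j$. Let $d_j$ be the signed distance to $\partial N_j$, positive outside. Choose $d_0>0$ so that each shell $\{|d_j|\le3d_0\}$ lies in the contracting neighborhood, misses $S_j$, and has smooth strictly mean convex level sets. Put $\rho(t)=\exp(-B/(t+2d_0))$ for $t>-2d_0$, and $\rho(t)=0$ otherwise. For large $B$ the ratio $\rho''/\rho'$ is large on $(-2d_0,3d_0]$. Then on $\{d_j\le3d_0\}$ the Hessian of $\rho(d_j)$ has trace at least $c\rho'(d_j)$ on every $2$-plane, for some $c>0$.

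Hence, for small $h$, the flow of $-\nabla\rho(d_j)$ does not increase $\A^h$ of any surface in $\{d_j\le d_0\}$. It fixes $S_j$ and preserves $N_j$. In a fixed time it carries $\{d_j\le d_0\}$ into $N_j$. We cut the vector field off outside $\{d_j\le2d_0\}$, and call the flow up to that time the \emph{squeeze}. These properties persist for metrics $g'$ near $g$.

Next we make a consistent choice of sides. Fix $v_0>0$ and $0<r_0<d_0/4$ with the following property. Move a set of volume at most $v_0$ by a diffeomorphism $C^1$-close to the identity, then by diffeomorphisms supported in $\nu$ balls of radius $r_0$, and then by part of a squeeze. Its volume then remains less than a quarter of the total volume. Fix $\eta_0\in(0,1)$ so that cycles of area at most $20\eta_0$ bound volume less than $v_0/10$, and so that $[\ell-\eta_0,\ell+\eta_0]$ contains no level different from $\ell$.

Consider a compact set of parameters on which $\ell-10\eta_0\le\Area(K_x)\le\ell+\eta_0$. Given a side of $K_x$ and a nearby $x'$ in this set, (F3) shows that exactly one side of $K_{x'}$ differs from it by volume less than $v_0$. So the sides form a double cover of this set. For $0<\eta<\eta_0$, an \emph{$\eta$-sided family} is a member of $\Pi$ of height less than $\ell+\eta_0$, together with a section $\Omega_x$ of this cover over
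\[Y_\eta=\{x\in Y:\Area(K_x)\ge\ell-\eta\}.\]
We use the same definition, with the same number $\ell$, for metrics $g'$ near $g$.

\begin{theorem}\label{thm:deform}\leavevmode
\begin{enumerate}
\item[(I)] For every $\kappa>0$ there is a family in $\Pi$ such that each active $K_x$ has area less than $\ell$ or is within $\kappa$ of $\C$.
\item[(II)] There is $J$ with the following property. Given $\eta$, let $g'$ be sufficiently close to $g$ and let $h$ be sufficiently small in $C^2$. Suppose that for $g'$ there is an $\eta$-sided family of height less than $\ell+\eta_0/2$. Then $g'$ has an $h$-critical pair, with constants $\cc$ and $J$, of mass in $[\ell-\eta_0,\ell+\eta_0]$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat both parts together and write $\A=\A^h$. In (I), take $g'=g$, $h=0$, $\eta=\eta_0/2$ and $a=\ell$, and choose sides arbitrarily. In (II), let $a$ be the infimum of $\sup_{Y_\eta}\A(K_x,\Omega_x)$ over all $\eta$-sided families. Every family in $\Pi$ has $g$-height at least $\ell$, so we may assume $\ell-\eta/4\le a\le\ell+3\eta_0/4$. In (II) we suppose that no $h$-critical pair has $\A=a$, and derive a contradiction.

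Let $\delta>0$ be small, and take a family with $\A<a+\delta$ on $Y_\eta$. In (II), the section extends to $\{x\in O:\Area(K_x)\ge\ell-10\eta_0\}$ for some open neighborhood $O$ of $Y_\eta$. Choose the remaining sides arbitrarily. In (I), let $O$ be any neighborhood of $Y_\eta$. Define the \emph{deficit}
\[D(x)=a+\delta-\A(K_x,\Omega_x).\]
It is at least $\eta/2$ on $Y\setminus Y_\eta$. Put $\theta=1/(20\nu)$.

Let $y\in Y_\eta$, and let $(K',\Omega')$ be a limit of $(K_{x_k},\Omega_{x_k})$ with $x_k\to y$. Call $K''=K_y\setminus K'$ a \emph{lost part}, and put $m=\Area(K'')$. For each diffeomorphism $\phi$ used below,
\begin{equation}\label{eq:key}
\big|\A(\phi K_y,\phi\Omega_y)-\A(\phi K',\phi\Omega')-\Area(\phi K'')\big|\le\theta\big(m+\Area(\phi K'')\big).
\end{equation}
This is trivial in (I). In (II), if $m\ge\eta_0$, it holds because $h$ is small. If $m<\eta_0$, then $\Omega_y\triangle\Omega'$ has volume at most $v_0$. Its image is then the smaller side of $\phi K''$, and we use the isoperimetric inequality and the smallness of $h$.

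Taking $\phi=\mathrm{id}$ gives $m\le2(\A(K_y,\Omega_y)-\A(K',\Omega'))$. So $\A$ is upper semicontinuous at $y$. Also, every $x$ close enough to $y$ has $(K_x,\Omega_x)$ as close as we wish to such a limit, with
\begin{equation}\label{eq:lost}
m\le2D(x).
\end{equation}
Shrink $O$ so that it misses $X_0$ and $D>0$ on it. All changes below have compact support in $O$, and sides are carried along.

\emph{Step 1: tightening.} Choose $C_0$ so that, under the time one flow of a small vector field $\xi$, the change of $\A$ differs from the first variation $\delta\A(\xi)$ by at most $C_0\|\xi\|^2$. Here we use the $C^2$ norm, and masses are at most $\Lambda$. For a small fixed $\epsilon_0>0$, put
\[G(V,\Omega)=\sup_{\|\xi\|\le\epsilon_0}\big(-\delta\A_{V,\Omega}(\xi)-2C_0\|\xi\|^2\big).\]
This function is nonnegative and lower semicontinuous, and it vanishes exactly at stationary pairs. For $y$ in the compact set $Y'=\{x\in Y:D(x)\le\eta/4\}$, choose $\xi_y$ attaining at least half of $G_y=G(K_y,\Omega_y)$.

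Removing a lost part changes $\delta\A(\xi_y)$ by at most $C\epsilon_0m$. By \eqref{eq:lost}, the first variations along $\xi_y$ at $x$ and at $y$ therefore differ by at most $D(x)/2$ for $x$ near $y$. Take functions $\varphi_i\ge0$ supported in finitely many such neighborhoods, with $\sum\varphi_i\le1$ and equality on $Y'$. Apply the time one flow of $\sum\varphi_i(x)\xi_{y_i}$. On $O\cup Y$ the new deficit satisfies
\begin{equation}\label{eq:tight}
D_1(x)\ge\tfrac12D(x)+\sum\varphi_i(x)\big(\tfrac12G_{y_i}+C_0\|\xi_{y_i}\|^2\big).
\end{equation}

Let $\delta\to0$, with the approximation by limit parts accurate to within $\delta$. Consider active points $x$ with $D_1(x)\to0$. By \eqref{eq:tight}, $D(x)$ and the vector fields tend to zero. By \eqref{eq:lost}, the pairs at $x$ and at the relevant $y_i$ have the same limits. So \eqref{eq:tight} shows that \emph{every limit of the new pairs at such points is $\A$-stationary}.

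The estimates \eqref{eq:key} and \eqref{eq:lost} hold for the new family, with $D_1$ in place of $D$, by the same proof. We keep the notation $K_x$.

\emph{Step 2: deformations in annuli.} Let $Y''$ be the closure of the set of active $x$ with $D_1(x)\le10\nu\delta$. In (I) we also require $\dist(K_x,\C)\ge\kappa'$ before taking the closure, where $\kappa'>0$ is small. Points of $Y''$ satisfy $D_1\le10\nu\delta$. In (I) they have distance at least $\kappa'/2$ from $\C$ when $\delta$ is small.

For any fixed $J$ there is $\alpha>0$ with the following property for all small $\delta$: each $y\in Y''$ has $J$ admissible annuli with an $(\alpha,\delta)$-deformation in every one. Otherwise Step 1 gives an $h$-critical pair with $\A=a$. This is excluded by assumption in (II), and by Theorem \ref{thm:reg}(b) in (I).

Delete the annuli of outer radius greater than $r_0$. Their number is bounded in terms of $r_0$. Also delete each annulus that contains more than the fraction $\theta$ of the area of some lost part of $K_y$. By (F3) there are at most $\cc/\theta$ of these. We fix $J=J(n,\cc,r_0)$ so that $2\nu+1$ annuli remain.

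Let $\phi_t$ be the deformation in a remaining annulus, and let $\Delta_t(x)$ be the change it causes in $\A(K_x,\Omega_x)$. Every lost part satisfies $\Area(\phi_tK'')\ge(1-\theta)m$. So by \eqref{eq:key}, the change for $(K',\Omega')$ is at most $\Delta_t(y)+5\theta m$. Hence for $x$ near $y$ and all $t$,
\begin{equation}\label{eq:cost}
\Delta_t(x)\le\Delta_t(y)+10\theta D_1(x)+\delta .
\end{equation}

Take a standard cover of $Y''$ by such neighborhoods. We assign one annulus to each $O_i$ so that intersecting sets receive disjoint annuli. Among all annuli of the sets not yet treated, assign one with the smallest outer radius to its set. Then delete the annuli of neighboring sets that meet it. By admissibility each neighbor loses at most two annuli, so the process can be completed.

Run the $i$-th deformation to time $\chi_i(x)$. The supports are disjoint, so the changes of $\A$ add. By \eqref{eq:cost} the new deficit satisfies
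\begin{equation}\label{eq:D2}
D_2\ge\tfrac12D_1-2\nu\delta\quad\text{on }O\cup Y,\qquad D_2\ge\alpha-2\nu\delta\quad\text{on }Y''.
\end{equation}
For small $\delta$, it follows that $\A<a$ on $Y''$ and at all active points with $D_1>10\nu\delta$.

In (II) this covers all of $Y$. So $\A<a$ on a neighborhood $O'$ of $Y$. Here we use semicontinuity of $\A$ at points of $Y_\eta$. At the other points of $Y$ we have $D_2\ge\eta/10$, and we use semicontinuity of area and the smallness of $h$.

In (I), the remaining active surfaces were within $\kappa'$ of $\C$. They have been changed only in $\nu$ balls of radius $r_0$, and their area has increased by at most $C\delta$. Choose $r_0$, then $\kappa'$, then $\delta$ small. These surfaces are then still as close to $\C$ as we wish. By (F3), $Y$ has a neighborhood $O'$ on which every surface has area less than $\ell$ or is as close to $\C$ as we wish.

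\emph{Step 3: restoring admissibility.} Pinched tori have remained pinched. Points of $S^3$ have moved by less than $d_0$, so $K_x\subset\{d_j\le d_0\}$ on $Z_j$. The compact set $X\setminus(O'\cup P)$ is covered by the disjoint open sets $Z_j$, so it meets each of them in a compact set. Apply the $j$-th squeeze with a cutoff in $x$ that is supported in $Z_j\cap O$. Take the cutoff equal to $1$ on the part of that compact set lying in the supports of Steps 1 and 2. Then replace $Z_j$ by the open set $\{x\in Z_j:K_x\subset N_j\}$. The result belongs to $\Pi$, its active set lies in $O'$, and $\A$ has not increased.

In (I), suppose that a surface in $\{d_j\le d_0\}$ is very close to an element of $\C$. That element is then a multiple of $S_j$, which the squeeze fixes. So the surface stays close to $\C$. This proves (I).

In (II), the new set $Y_\eta$ lies in $O$, and its points have deficit at most $2\eta_0$. By \eqref{eq:tight} and \eqref{eq:D2}, their original area was at least $\ell-10\eta_0$. So their sides come from the extended section. By the choice of $v_0$, $r_0$ and $\eta_0$, the transported sides again form a section. We have an $\eta$-sided family with $\max_{Y_\eta}\A<a$, which contradicts the definition of $a$.
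\end{proof}

\subsection{Relative min-max theorem}

\begin{theorem}\label{thm:minmax}
If $0<\ell=\mathbf L(\Pi)<\Lambda-1$, then $\ell$ is a level. In every element of $\C$, each unstable sphere has multiplicity one.
\end{theorem}

\begin{proof}
If $\C$ were empty, Theorem \ref{thm:deform}(I) would give a family of height less than $\ell$. So $\ell$ is a level.

Take the family from (I) with $\kappa$ small, and choose a side of the cycle in each element of $\C$. The nearby sides form a section over the compact set of active points with area at least $\ell$. It extends to a neighborhood, and hence to $Y_{2\eta}$ for some $\eta>0$. So for every $g'$ near $g$ this family is $\eta$-sided, with height less than $\ell+\eta_0/2$.

Take $g'$ bumpy and $h$ as in Theorem \ref{thm:reg}(c). Apply Theorem \ref{thm:deform}(II) to $\varepsilon h$ and let $\varepsilon\to0$. We obtain a sum of disjoint $g'$-minimal spheres and tori, of total mass in $[\ell-\eta_0,\ell+\eta_0]$, whose unstable components have multiplicity one.

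Now let $g'\to g$ and apply Theorem \ref{thm:cpt} to the components. A component that converges to an unstable sphere does so smoothly. It is therefore unstable and has multiplicity one. By nondegeneracy, no two components converge to the same unstable sphere. The limiting mass is a level, so it equals $\ell$. Thus $\ell$ is a sum of areas in which each unstable sphere occurs at most once. By (G3), the coefficients of the unstable spheres are the same in every such expression for $\ell$.
\end{proof}

\section{Morse inequalities}\label{sec:morse}

We keep the assumption $0<\ell=\mathbf L(\Pi)<\Lambda-1$ and show how to pass below $\ell$. The modifications in this section may increase the complexity. They never change the tori over $X_0$.

\subsection{Stable spheres and disconnected limits}

\begin{proposition}\label{prop:localize}
For every small $w>0$ there is an admissible family over $(X,X_0,L)$ with the following property. If $x$ is active and $\Area(K_x)\ge\ell$, then $x\notin\bigcup\overline Z_j$, and $K_x$ is $w$-close to a torus or an unstable sphere in $\M$ of area $\ell$.
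\end{proposition}

\begin{proof}
Take the family of Theorem \ref{thm:deform}(I). We write $o(1)$ for quantities that tend to zero with $\kappa$, for fixed $w$. The active points of area at least $\ell$ split into compact sets $Y_V$, one for each $V\in\C$. Choose open neighborhoods $O_V$ whose closures are disjoint and miss $X_0$. We require that on $\overline O_V$ each $K_x$ is within $\kappa$ of a limit part of some $K_y$ with $y\in Y_V$. Then, for each fixed closed set $C\subset S^3$,
\begin{equation}\label{eq:dom}
\Area(K_x\cap C)\le\|V\|(C)+o(1)\qquad\text{on }\overline O_V.
\end{equation}
If $V$ is not a multiple of $S_j$, then $\|V\|(\overline N_j)<\ell$, and we remove $\overline O_V$ from $Z_j$. By \eqref{eq:dom}, the points that become active have area less than $\ell$.

Choose compact neighborhoods $Y'_V\subset O_V$ of $Y_V$. By upper semicontinuity there is a continuous function $a(x)>\Area(K_x)$ with $a\le\ell+o(1)$ on each $O_V$, and $a\le\ell$ at the active points outside the interiors of the $Y'_V$. We apply Proposition \ref{prop:cut} with $O_V$, $Y'_V$ and $a$, in regions whose closures miss $\spt V$. By \eqref{eq:dom} we may take $\mu=o(1)$. We add to $P$ the open sets on which the cuts produce pinched tori. Afterwards only active points in the sets $Y'_V$ can have area at least $\ell$.

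\emph{Case I: $\spt V$ is disconnected.} Cut in a region parallel to one component and separating it from another. Each active surface over $Y'_V$ now misses one side of the region. By \eqref{eq:dom} its area is less than $\ell$.

\emph{Case II: $V$ is a multiple of $S_j$.} Cut in $S_j\times(w/2,w)$ and then in $S_j\times(-w,-w/2)$. Both regions lie in $N_j$, so the surfaces over $Z_j$ stay in $N_j$. Each active surface over $Y'_V$ now has area $o(1)$ or lies in $U_w\subset N_j$. Add the open set $\{x\in O_V:K_x\subset N_j\}$ to $Z_j$. The sets $Z_i$ remain disjoint.

\emph{Case III: $\spt V$ is a torus or an unstable sphere $\Sigma$.} Its multiplicity is one, by the genus bound and Theorem \ref{thm:minmax}. Cut on both sides of $\Sigma$ as in Case II. An active surface over $Y'_V$ of area at least $\ell$ now lies in $U_w$ and has area at most $\ell+o(1)$. It differs from the old surface by a set of area $o(1)$. The old surface therefore had area $\ell-o(1)$ or more, and so was within $o(1)$ of $\Sigma$. Hence the new one is homologous to $\Sigma$ in $U_w$, and it is $w$-close to $\Sigma$.
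\end{proof}

\subsection{Unstable spheres and tori}
Fix one of the remaining surfaces $\Sigma$. Let $Y_\Sigma$ be the compact set of active points of area at least $\ell$ that belong to it. A limit part of a $w$-close surface is homologous in $U_w$ to $\Sigma$ or to zero. In the second case its complement is homologous to $\Sigma$, so its own area is at most $Cw$. Thus $Y_\Sigma$ has a neighborhood $O_\Sigma$ on which each $K_x$ lies in $U_w$, and is either $w$-close to $\Sigma$ or of area less than $Cw$. We take these neighborhoods disjoint from each other, from $X_0$, and from the $Z_j$.

If $\Sigma$ is a torus, (F1) allows us to assume that $\pi F_x$ has degree $\pm1$ on all of $O_\Sigma$. Then every $K_x$ there is $w$-close to $\Sigma$, and
\begin{equation}\label{eq:triv}
(\pi F_x)_*:L_x\longrightarrow H_1(\Sigma;\Z)
\end{equation}
trivializes $L$ over $O_\Sigma$. In particular no torus there is pinched, so all points of $O_\Sigma$ are active.

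Suppose now that $\Sigma$ is nondegenerate, of index $m$. Take $\Psi_v$ from Theorem \ref{thm:white}, so close to the identity that it at most doubles areas. There is a neighborhood $\mathcal U$ of $\Sigma$, independent of $w$, with the following properties. For $K\in\mathcal U$, the function $v\mapsto\Area(\Psi_vK)$ is concave, has maximum at least $\ell$, and is less than $\ell$ for $|v|=1$. For small $w$, all $Cw$-close surfaces belong to $\mathcal U$.

Choose a continuous function $\tau:X\to[0,4]$, compactly supported in $O_\Sigma$ and equal to $4$ near $Y_\Sigma$. Put
\[Y^\circ=\{x\in Y:\Area(K_x)\ge\ell/2\}\cap\overline{\{0<\tau<4\}}.\]
This set is compact. Its surfaces are $w$-close to $\Sigma$ and have area less than $\ell$.

\begin{lemma}\label{lem:descent}
There is a continuous map $v:X\to\overline B{}^m$ such that $|v(x)|=1$ and $\Area(\Psi_{sv(x)}K_x)<\ell$ for all $x\in Y^\circ$ and $s\in[0,1]$. If $m=0$, then $Y^\circ$ is empty.
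\end{lemma}

\begin{proof}
For $x\in Y^\circ$, the set $C_x=\{v:\Area(\Psi_vK_x)\ge\ell\}$ is nonempty, compact and convex, and it does not contain $0$. This proves the last assertion. By upper semicontinuity the graph of $x\mapsto C_x$ is closed.

Put $q_k=\sum\varphi_iq_i$, where $\varphi_i$ is a partition of unity on $Y^\circ$ with supports of diameter less than $1/k$, and $q_i\in C_{x_i}$ for some $x_i\in\spt\varphi_i$. If $x_k\to x$, then every limit point of $q_k(x_k)$ lies in $C_x$. By convexity, the closed ray from $0$ opposite to a point of $C_x$ misses $C_x$. So by compactness, for large $k$ and all $x\in Y^\circ$, we have $q_k(x)\neq0$ and the opposite ray misses $C_x$. Extend $v=-q_k/|q_k|$ by Tietze's theorem.
\end{proof}

\begin{proposition}\label{prop:sphere}
If $\Sigma$ is an unstable sphere and $w$ is small, the family can be changed in $O_\Sigma$ so that all active surfaces over $O_\Sigma$ have area less than $\ell$.
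\end{proposition}

\begin{proof}
Choose $r$ small and then $w$ small. By Lemma \ref{lem:short} we can apply Lemma \ref{lem:pinch} to the compact set $\{\tau\ge2,\ \Area(K_x)\ge\ell/2\}$, inside the open set $\{\tau>1\}$. Add a neighborhood of the compact set to $P$. The area involved in the collapses is at most $Cr^2$, plus a term that tends to zero with $w$. So the $w$-close surfaces stay in $\mathcal U$, and the others keep area less than $\ell/2$.

Now apply $\Psi_{\min(\tau,1)v}$. The surfaces of small area stay below $\ell$. Every other active point with $\tau>0$ lies in $Y^\circ$. If $\tau\le1$, its area is less than $\ell$ by Lemma \ref{lem:descent}. If $\tau>1$, the same holds because $|v|=1$.
\end{proof}

\begin{proposition}\label{prop:cell}
Let $\Sigma$ be a nondegenerate torus of index $m$, and let $w$ be small. Then there are compact spaces $X_0\subset X'\subset\widehat X$ and a map $p:X\to\widehat X$, equal to the identity on $X_0$, such that:
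\begin{enumerate}
\item $\widehat X$ is obtained from $X'$ by attaching one $m$-cell;
\item $(L,Q)$ is the pullback of a local system on $\widehat X$;
\item $X'$ contains $X\setminus O_\Sigma$ and carries an admissible family which is unchanged there and has area less than $\ell$ elsewhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:interp} with the function $\min((\tau-1)_+,1)$. On $\{\tau\ge2\}$ the maps $F_x$ are now homeomorphisms onto $\Sigma$. By Lemma \ref{lem:link}(2), the trivialization \eqref{eq:triv} there takes $Q$ to the self-linking form of $\Sigma$. Next apply $\Psi_{\min(\tau,1)v}$. As in the previous proof, the area is less than $\ell$ on $O_\Sigma\cap\{\tau\le3\}$. On $\{\tau\ge2\}$ we have $K_x=\Psi_{v(x)}\Sigma$.

Identify each point $x$ of $\{\tau=3\}$ with $v(x)\in S^{m-1}$, and put
\[X'=\{\tau\le3\}\cup_vS^{m-1},\qquad \widehat X=\{\tau\le3\}\cup_v\overline B{}^m.\]
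Let $p$ be the quotient map on $\{\tau\le3\}$ and $p=v$ on $\{\tau\ge3\}$. Over $\overline B{}^m$ use the constant lattice $H_1(\Sigma;\Z)$, glued by \eqref{eq:triv}. Over $S^{m-1}$ use the tori $\Psi_v\Sigma$. Near $S^{m-1}$ the surfaces in $X'$ form a continuous family of smooth tori, so the axioms hold. Finally, $X'$ embeds in a Euclidean space by $x\mapsto((3-\tau)x,3-\tau,v(x))$ and $v\mapsto(0,0,v)$.
\end{proof}

\subsection{The inequalities}
The automorphism group of $(\Z^2,mn)$ is $\Z_2\times\Z_2$, generated by $-1$ and the exchange of coordinates. So $L$ is classified by two classes $\omega_1,\omega_2\in H^1(X)$. Let $b_k(\Phi)$ be the dimension of the degree $k$ part of
\[\Z_2[\omega_1,\omega_2]\smile u\ \subset\ H^*(X,X_0).\]

\begin{theorem}\label{thm:morse}
Assume \textup{(G1)--(G3)}. Let $\Phi$ be an admissible family of height $\ell_0<\Lambda-1$.
\begin{enumerate}
\item If $u\smile\omega_{i_1}\smile\dots\smile\omega_{i_k}\ne0$, then there are at least $k+1$ embedded minimal tori of area at most $\ell_0$.
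\item If all tori in $\M$ are nondegenerate, then for every $k$ at least $b_k(\Phi)$ of them have index $k$ and area at most $\ell_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the number of levels in $(0,\ell_0]$, for all parameter spaces and complexities at once. If $u=0$ there is nothing to prove. Otherwise $\ell=\mathbf L(\Pi)$ is a level in $(0,\ell_0]$, by Proposition \ref{prop:positive} and Theorem \ref{thm:minmax}. Apply Propositions \ref{prop:localize} and \ref{prop:sphere}. If no torus has area $\ell$, the height is now less than $\ell$ and the classes are unchanged, so the induction hypothesis applies. Assume that some torus has area $\ell$.

(1) We may assume $k\geq1$. For each torus $\Sigma$ of area $\ell$, remove from $X$ an open neighborhood $O'_\Sigma\Subset O_\Sigma$ of $Y_\Sigma$. The family over the remaining set $X'$ has height less than $\ell$. The class $\omega_{i_k}$ vanishes on $\bigcup\overline{O'_\Sigma}$, by \eqref{eq:triv}. So $u\smile\omega_{i_1}\smile\dots\smile\omega_{i_{k-1}}$ is nonzero on $(X',X_0)$, since otherwise the full product would come from $H^*(X,X)=0$. By induction there are $k$ tori of area less than $\ell$.

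(2) Apply Proposition \ref{prop:cell} to a torus of area $\ell$ and index $m$. The classes $u,\omega_1,\omega_2$ are defined on $\widehat X$, and they pull back to the corresponding classes on $X$ and on $X'$. So the module $\Z_2[\omega_1,\omega_2]\smile u$ of $\widehat X$ maps onto those of $X$ and of $X'$. The kernel of the second map lies in the image of $H^*(\widehat X,X')$, which is $\Z_2$ in degree $m$ and zero otherwise. Thus, on passing from $X$ to $X'$, the number $b_m$ drops by at most one and no other $b_k$ drops. Do this for each torus of area $\ell$. The resulting family has height less than $\ell$, and the induction hypothesis applies.
\end{proof}

\section{Proof of the main theorem}\label{sec:final}

\subsection{A 9-parameter family of tori}
We use a truncated version of the canonical family of Marques and Neves \cite{MN14}, taken over all Clifford tori as in \cite{LW,CL}.

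\begin{proposition}\label{prop:initial}
There is an admissible family $\Phi_0$, with all $Z_j$ empty and independent of $g$, such that
\[\Z_2[\omega_1,\omega_2]\smile u\ \cong\ H^{*-5}(\RP^2\times\RP^2).\]
In particular $(b_5,\dots,b_9)=(1,2,3,2,1)$, and the product of $u$ with some monomial of degree four is nonzero.
\end{proposition}

\begin{proof}
Let $\mathcal T\cong\RP^2\times\RP^2$ be the space of Clifford tori, and put $L_T=H_1(T;\Z)$. The rotations $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$ and $(z_1,z_2)\mapsto(z_2,z_1)$ preserve the standard Clifford torus. They induce the two generators of the automorphism group of its lattice. Since $SO(4)$ is connected, the monodromy $\pi_1(\mathcal T)\to\Z_2\times\Z_2$ is onto, and hence is an isomorphism. So $\omega_1,\omega_2$ generate the ring $H^*(\mathcal T)$.

Each side of $T$ determines an isotropic line, spanned by its meridian. So the unit vectors of $E_T$ correspond to the sides of $T$. Let
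\[X=\{(T,t,z):T\in\mathcal T,\ t\in E_T,\ |t|\le1,\ z\in\overline B{}^4\},\qquad X_0=\partial X.\]
This is a $5$-disk bundle over $\mathcal T$. Fix a small $r>0$. Choose conformal dilations $G_z$, depending continuously on $z\in\overline B{}^4$, such that $G_z$ maps $S^3\setminus B(-z,\pi/8)$ into $B(z,r)$ when $|z|=1$. Let $T_t$ be the torus parallel to $T$ at distance $(\pi/4-\epsilon)|t|$ on the side of $t$. Consider the family $G_z(T_t)$ with its natural marking.

At a point of $X_0$ with $t\ne0$, the isotropic line $t/|t|$ is carried by a ball of radius $r$. For $|t|=1$ this holds once $\epsilon$ is small. For $|z|=1$, take the meridians over two antipodal points of the core circle. They are at distance at least $\pi/2$, so one of them misses $B(-z,\pi/8)$. For the same reason, both lines are carried by $B(z,r)$ when $t=0$ and $|z|=1$.

Apply Lemma \ref{lem:pinch} to $X_0$ to obtain $\Phi_0$. The statements of the previous paragraph remain true with radius $(C+1)r$. For small $r$ we can use them in \eqref{eq:section} with $\psi=\mathrm{id}$. On the boundary of one fiber $[-1,1]\times\overline B{}^4$, choose the partition of unity so that $s^+-s^-$ has the sign of $t$. Where $t=0$, the second component of $\sigma$ has positive inner product with $z$. Thus $\sigma(t,z)$ is never a negative multiple of $(t,z)$, and it has degree one. So $u$ restricts to a generator on each fiber. It is therefore the Thom class, and the Thom isomorphism finishes the proof.
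\end{proof}

\subsection{Perturbation of the metric and conclusion}
The following perturbation is modeled on the one in \cite{CL}.

\begin{lemma}\label{lem:perturb}
Suppose that every stable embedded minimal sphere of $g$ has a contracting neighborhood, and that $g$ has finitely many embedded minimal tori of area at most $\Lambda+2$. Then there are metrics $g^*$ arbitrarily close to $g$ that satisfy \textup{(G1)--(G3)}, have the same embedded minimal tori of area at most $\Lambda$, and agree with $g$ near these tori.
\end{lemma}

\begin{proof}
Consider minimal spheres of area at most $\Lambda+2$. No sequence of other minimal surfaces can converge to a stable sphere. So by Theorem \ref{thm:cpt} the stable spheres are finite in number, and the unstable ones form a compact set $\mathcal K$. Let $\Gamma$ be the union of the stable spheres and the tori of area at most $\Lambda+2$.

Each $\Sigma\in\mathcal K$ has a nonempty open subset outside $\Gamma$, and a nontrivial Jacobi field cannot vanish on an open set. By compactness there are $f_1,\dots,f_q\in C_c^\infty(S^3\setminus\Gamma)$ whose normal derivatives span the cokernel of the Jacobi operator of every $\Sigma\in\mathcal K$. Put $g_s=\exp(2\sum s_if_i)g$.

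Let $s$ be small, and consider a $g_s$-minimal sphere or torus of area at most $\Lambda+1$. By Theorem \ref{thm:cpt}, it is either smoothly close to $\mathcal K$, and hence unstable, or it lies near one of the surfaces in $\Gamma$. In the second case it is $g$-minimal, and so it is one of those surfaces. By the implicit function theorem, the pairs $(s,\Sigma)$ with $\Sigma$ a $g_s$-minimal sphere near $\mathcal K$ form a smooth $q$-manifold. Take a regular value $s$ of its projection to $\R^q$. Then these spheres are nondegenerate, and those of area at most $\Lambda+1$ are finite in number.

For each of them choose a small ball that meets it and none of the other surfaces under discussion. Make a small conformal change in this ball, with zero normal derivative along the sphere. The spheres stay minimal and nondegenerate, and their areas vary independently. So we can arrange (G3). By the same compactness argument, no new minimal sphere or torus of area at most $\Lambda$ appears.
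\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bumpy} and \ref{thm:main}]
Let $g$ be as in Theorem \ref{thm:main}, and let $\Lambda$ be the $g$-height of $\Phi_0$ plus $2$. For the first assertion we may assume that $g$ has finitely many embedded minimal tori. For the second, Theorem \ref{thm:cpt} shows that only finitely many have area at most $\Lambda+2$. Indeed, they can accumulate neither at a nondegenerate torus nor at a sphere with a contracting neighborhood.

Take $g^*$ from Lemma \ref{lem:perturb}, so close to $g$ that $\Phi_0$ has height less than $\Lambda-1$. By Proposition \ref{prop:initial} and Theorem \ref{thm:morse}(1), $g^*$ has five embedded minimal tori of area at most $\Lambda$. In the nondegenerate case, Theorem \ref{thm:morse}(2) gives at least $1,2,3,2,1$ such tori of index $5,6,7,8,9$, respectively. These tori are $g$-minimal with the same indices, because $g^*=g$ near them. This proves Theorem \ref{thm:main}.

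For a bumpy metric, stable spheres are strictly stable and all minimal tori are nondegenerate. So Theorem \ref{thm:bumpy} follows.
\end{proof}

\end{document}
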